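\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\E{\mathbf{E}}
\newcommand\I{\mathbf{I}}
\renewcommand\P{\mathbf{P}}
\renewcommand\H{\mathbf{H}}
\newcommand\eps{\varepsilon}
\newcommand\ent{{\operatorname{ent}}}
\newcommand\PFR{{\operatorname{PFR}}}
\newcommand\Var{\operatorname{Var}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Id{\operatorname{Id}}

\numberwithin{equation}{section}

\begin{document}

\title{Sumsets, entropy and Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

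\subjclass[2020]{Primary 11B30, 94A17}

\begin{abstract}
Green, Manners and Tao deduced the weak Polynomial Freiman--Ruzsa conjecture over $\Z$ from the Polynomial Freiman--Ruzsa conjecture over $\F_2$, which they later proved with Gowers. We give a short, self-contained proof of the integer statement that makes no use of finite fields: if $A \subseteq \R^D$ is finite and $|A+A| \leq K|A|$, then some affine subspace of dimension at most $16 \log K$ contains at least $K^{-8}|A|$ points of $A$. The subspace is found by minimising a single function over ways of observing a random point of $A$ through Gaussian noise.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

\emph{Notation.} Logarithms are natural, and the norm on $\R^m$ is Euclidean. Entropy and mutual information are written $\H$ and $\I$; the facts we need about them are in Appendix~\ref{app}. For symmetric matrices, $Q \preceq Q'$ means that $Q'-Q$ is positive semidefinite. Error terms $O(\cdot)$ refer to a parameter $\eps \to 0^+$, and may depend on the other data.

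\subsection{Entropy doubling and subspaces}

Let $X$ be a random variable taking finitely many values in $\R^D$. Let $X'$ be an independent copy of $X$, and put
\[ S \coloneqq X + X', \qquad k(X) \coloneqq \H(S) - \H(X). \]
Thus $e^{k(X)}$ is the entropic doubling constant of~\cite{tao,gmt}. Our results all follow from the next statement.

\begin{theorem}\label{ent-main}
There is a linear subspace $V \leq \R^D$ such that, if $\pi \colon \R^D \to \R^D/V$ is the quotient map, then
\[ \H(\pi(X)) + \tfrac12 \dim V \leq 8k(X). \]
\end{theorem}

\subsubsection*{Gaussian observations}
To find $V$ we replace the projection $\pi$ by a noisy linear map. Given a linear map $L \colon \R^D \to \R^m$, let
\[ Y \coloneqq LX + Z, \]
where $Z$ is a standard Gaussian vector in $\R^m$, independent of $(X,X')$. Write $\Sigma(y)$ for the covariance matrix of $X$ given $Y = y$, and set
\begin{equation}\label{delta-def}
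M \coloneqq \E\, \Sigma(Y), \qquad \delta \coloneqq \E \bigl| LX - \E(LX | Y) \bigr|^2 = \tr (L M L^\top).
\end{equation}
The function to be minimised is
\begin{equation}\label{phi-def}
\Phi(Q) \coloneqq \I(X : Y) + \delta - 8\, \I(S : Y), \qquad \text{where } Q \coloneqq L^\top L .
\end{equation}
We check in Lemma~\ref{cts} that the right-hand side depends on $L$ only through $Q$.

The first term of $\Phi$ stands in for $\H(\pi(X))$, and the last is at least $-8k(X)$. The term $\delta$ is a soft version of $\dim V$: informally, it counts the directions in which $LX$ is so spread out that the signal cannot be told from the noise. The main estimate describes the effect of observing one direction slightly more accurately.

\begin{proposition}\label{key}
With the notation above, for every $v \in \R^D$ we have
\[ \Phi(Q + \eps vv^\top) \leq \Phi(Q) + \eps \bigl( |LMv|^2 - \tfrac12 \langle v, Mv\rangle \bigr) + O(\eps^2). \]
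\end{proposition}

We will minimise $\Phi$ subject to $0 \preceq Q \preceq n \Id$. By Proposition~\ref{key}, at most $2\delta$ eigenvalues of the minimiser are below $n$. In the remaining directions the noise becomes negligible as $n \to \infty$, and this yields Theorem~\ref{ent-main}.

\begin{remark*}
The tools used here have a long history. Differentiating mutual information by adding a weak Gaussian observation is the method of Guo, Shamai and Verd\'u~\cite{gsv}. The derivative of the mean square error is also known~\cite{pp}, and the same calculus underlies Eldan's stochastic localisation~\cite{eldan}. Wu and Verd\'u~\cite{wv} used the normalised error $\delta$ to define a notion of dimension. Estimation errors were applied to the entropy of sums in~\cite{vg,em}, and a Poincar\'e inequality was used to gain in a projection inequality for sums by Johnson and Barron~\cite{jb}. The idea that small entropy growth forces a distribution, at most scales, to be spread out along a subspace and concentrated transversally to it is Hochman's~\cite{hochman}, in fixed dimension. Minimising an entropy functional over a compact set is also the strategy of~\cite{ggmt}. The contribution of this paper is the function~\eqref{phi-def}, the estimate of Proposition~\ref{key}, and their use to produce a subspace.
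\end{remark*}

\subsection{Dimension of sets with small doubling}

For a finite non-empty $A \subseteq \R^D$, write $\dim A$ for the dimension of its affine span.

\begin{theorem}[Weak PFR]\label{main}
Let $A \subseteq \R^D$ be finite and non-empty, with $|A+A| \leq K|A|$. Then there is $A' \subseteq A$ with
\[ |A'| \geq K^{-8} |A| \qquad \text{and} \qquad \dim A' \leq 16 \log K. \]
\end{theorem}

\subsubsection*{Earlier work}
For $A \subseteq \Z^D$, and with unspecified constants, this statement is known as the weak Polynomial Freiman--Ruzsa (PFR) conjecture over $\Z$. Manners~\cite{manners} obtained dimension $O(\log K)$ with density $\exp(-O(\log^2 K))$. P\'alv\"olgyi and Zhelezov~\cite{pz} obtained polynomial density for a weaker notion of dimension.

The main theorem of Green, Manners and Tao~\cite[Theorem 1.11]{gmt} gives dimension $O(\log K)$ with density
\begin{equation}\label{gmt-bound}
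\exp\bigl(-O(\log^{2 - 1/C_{\PFR}} K)\bigr).
\end{equation}
Here $C_{\PFR}$ is any exponent such that each $B \subseteq \F_2^n$ with $|B+B| \leq K|B|$ can be covered by $\exp(O(\log^{C_{\PFR}} 2K))$ cosets of a subspace of size at most $|B|$. In particular PFR over $\F_2$, the assertion that $C_{\PFR} = 1$ is admissible, implies weak PFR over $\Z$~\cite[Corollary 1.12]{gmt}. Gowers, Green, Manners and Tao~\cite{ggmt} then proved PFR over $\F_2$. They record Theorem~\ref{main} for subsets of $\Z^D$, with $110$ and $40/\log 2$ in place of $8$ and $16$. Green's notes~\cite[Sections 6 and 7]{green} give an exposition of the two theorems.

Theorem~\ref{main} contains~\eqref{gmt-bound} for every admissible $C_{\PFR}$, and needs no hypothesis about $\F_2$. The route through~\cite{gmt,ggmt}, which is the only earlier proof known to us, requires the entropic form of PFR over $\F_2$, a bound for the entropy of $A$ modulo $2$, an iterative construction of a subgroup of $\F_2^D$, and an induction on fibres using the fibring inequality. None of these steps occurs below. Beyond the basic rules for entropy, we use only two elementary facts about Gaussians, both proved in the appendix. On the other hand, our argument gives no information about PFR over $\F_2$ itself.

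\subsubsection*{Two sets}
The induction in~\cite{gmt} proves a statement about pairs of sets, and this too follows from Theorem~\ref{ent-main}. If $X_A, X_B$ are independent and uniform on $A, B$, the entropic Ruzsa distance is
\[ d_\ent(A,B) \coloneqq \H(X_A - X_B) - \tfrac12 \H(X_A) - \tfrac12 \H(X_B). \]

\begin{corollary}\label{bipartite}
Let $A, B \subseteq \R^D$ be finite and non-empty, and put $d \coloneqq d_\ent(A,B)$. Then there are non-empty $A' \subseteq A$ and $B' \subseteq B$ with
\[ \log \frac{|A|}{|A'|} + \log \frac{|B|}{|B'|} \leq 32 d \qquad \text{and} \qquad \dim A', \dim B' \leq 32 d. \]
\end{corollary}

This contains Theorems 1.6, 7.3 and 9.3 of~\cite{gmt}.

\subsubsection*{Plan of the paper}
Section~\ref{sec-obs} shows how knowledge of $X+X'$ helps in estimating $X$ from $Y$. Section~\ref{sec-key} deduces Proposition~\ref{key}, and Section~\ref{sec-min} carries out the minimisation, proving Theorem~\ref{ent-main}. The statements about sets are derived in Section~\ref{sec-sets}.

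\section{Gaussian observations and sums}\label{sec-obs}

This section contains the one step in which the additive structure is used, Lemma~\ref{sum-lemma}. We start from Bayes' formula, which reads
\begin{equation}\label{bayes}
\P(X = x | Y = y) \propto \P(X = x) \exp\bigl( \langle y, Lx \rangle - \tfrac12 |Lx|^2 \bigr).
\end{equation}

\begin{lemma}\label{cts}
Formula~\eqref{phi-def} defines a continuous function on the positive semidefinite $D \times D$ matrices, and $\Phi(0) = 0$.
\end{lemma}

\begin{proof}
The component of $Y$ orthogonal to the range of $L$ is independent noise, and may be discarded. Two maps with the same $L^\top L$ differ by an isometry between their ranges. Hence $\Phi$ is well defined, and we may take $L = Q^{1/2}$.

For each value of $(X,Z)$, the probabilities~\eqref{bayes} at $y = LX+Z$ are continuous in $L$. The quantities $\H(X|Y)$, $\H(S|Y)$ and $M$ are expectations of bounded continuous functions of these probabilities, so $\Phi$ is continuous by bounded convergence. When $L = 0$, all three terms of~\eqref{phi-def} vanish.
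\end{proof}

For this section and the next, fix $L$ and $v$. Put $U \coloneqq \langle v, X \rangle$ and
\[ u(y) \coloneqq \E(U | Y = y), \qquad c(y) \coloneqq L \Sigma(y) v. \]
Thus $c(y)$ is the covariance of $LX$ with $U$ given $Y = y$. Both $u$ and $c$ are bounded and smooth, and differentiating~\eqref{bayes} gives
\begin{equation}\label{grad}
\nabla u = c.
\end{equation}
The mean square errors in estimating $U$ without and with the help of $S$ are
\[ \sigma^2 \coloneqq \E \Var(U | Y) = \langle v, Mv \rangle, \qquad \tau^2 \coloneqq \E \Var(U | Y, S). \]

\begin{lemma}\label{sum-lemma}
We have $4 \tau^2 \leq 2\sigma^2 + \E |c(Y)|^2 + |LMv|^2$.
\end{lemma}

\begin{proof}
From $Y$ and $S$ we can compute $LS - Y = LX' - Z$, which is an observation of $X'$ of the same kind as $Y$. So we have two estimates for $U$, namely $u(Y)$ and $\langle v, S\rangle - u(LS - Y)$. Their errors are $e(X,Z)$ and $-e(X',-Z)$ respectively, where
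\[ e(x,z) \coloneqq \langle v, x \rangle - u(Lx + z). \]
Each error has mean $0$ and variance $\sigma^2$, and the two are independent given $Z$. Put $b(z) \coloneqq \E\, e(X,z)$. The average of the two estimates is a function of $(Y,S)$, so its mean square error is at least $\tau^2$. Therefore
\begin{align*}
4\tau^2 &\leq \E \bigl( e(X,Z) - e(X',-Z) \bigr)^2 \\
&= 2\sigma^2 - 2\, \E\, b(Z) b(-Z) \leq 2 \sigma^2 + 2\, \E\, b(Z)^2,
\end{align*}
by Cauchy--Schwarz. Since $\E\, b(Z) = 0$, Lemma~\ref{poincare} gives
\[ 2\, \E\, b(Z)^2 \leq \E |\nabla b(Z)|^2 + |\E \nabla b(Z)|^2. \]
By~\eqref{grad} we have $\nabla b(z) = -\E\, c(LX + z)$. Hence $\E |\nabla b(Z)|^2 \leq \E |c(Y)|^2$ by Jensen's inequality, while $\E \nabla b(Z) = -\E\, c(Y) = -LMv$. The lemma follows.
\end{proof}

\section{Adding a weak observation}\label{sec-key}

We now compute the change in each term of $\Phi$. The change in $\delta$ will cancel the term $\E|c(Y)|^2$ in Lemma~\ref{sum-lemma}.

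\begin{proof}[Proof of Proposition~\ref{key}]
The map $\tilde L x \coloneqq (Lx, \sqrt{\eps} \langle v, x\rangle)$ satisfies $\tilde L^\top \tilde L = Q + \eps vv^\top$. The corresponding observation is $(Y,W)$, where
\[ W \coloneqq \sqrt{\eps}\, U + N \]
and $N$ is a standard Gaussian independent of $(X,X',Z)$.

We apply the chain rule, and then Lemma~\ref{weak} conditionally on $Y$, obtaining
\begin{equation}\label{change-1}
\I(X : Y, W) - \I(X : Y) = \I(X : W | Y) = \tfrac{\eps}{2} \sigma^2 + O(\eps^2).
\end{equation}
Next, $S$ and $W$ are independent given $(X,Y)$. Expanding $\I(X,S : W | Y)$ in two ways, and applying Lemma~\ref{weak} also conditionally on $(Y,S)$, we get
\begin{align}
\I(S : Y, W) - \I(S : Y) &= \I(X : W | Y) - \I(X : W | Y, S) \nonumber \\
&= \tfrac{\eps}{2} (\sigma^2 - \tau^2) + O(\eps^2). \label{change-2}
\end{align}

The new value of $\delta$ is
\[ \tilde\delta = \E \bigl| LX - \E(LX | Y, W) \bigr|^2 + \eps\, \E \Var(U | Y, W), \]
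and the second term is at most $\eps \sigma^2$. To bound the first, put
\[ \xi \coloneqq LX - \E(LX | Y), \qquad \omega \coloneqq W - \sqrt{\eps}\, u(Y), \]
so that $\E(\omega \xi | Y) = \sqrt{\eps}\, c(Y)$ and $\E(\omega^2 | Y) = 1 + \eps \Var(U|Y)$. The estimate $\E(LX|Y) + \sqrt{\eps}\, \omega\, c(Y)$ for $LX$ is a function of $(Y,W)$, and its mean square error is
\[ \E \bigl| \xi - \sqrt{\eps}\, \omega\, c(Y) \bigr|^2 = \delta - \eps\, \E |c(Y)|^2 + O(\eps^2). \]
The conditional expectation does at least as well, so
\begin{equation}\label{change-3}
\tilde\delta - \delta \leq \eps \bigl( \sigma^2 - \E |c(Y)|^2 \bigr) + O(\eps^2).
\end{equation}

Adding~\eqref{change-1} and~\eqref{change-3} and subtracting $8$ times~\eqref{change-2} gives
\[ \Phi(Q + \eps vv^\top) - \Phi(Q) \leq \eps \bigl( 4\tau^2 - \tfrac52 \sigma^2 - \E |c(Y)|^2 \bigr) + O(\eps^2). \]
By Lemma~\ref{sum-lemma}, the bracket is at most $|LMv|^2 - \frac12 \sigma^2$, as required.
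\end{proof}

\section{From observations to subspaces}\label{sec-min}

The subspace in Theorem~\ref{ent-main} will be a limit of subspaces read off from minimisers of $\Phi$.

\begin{proof}[Proof of Theorem~\ref{ent-main}]
After translating $X$ and passing to a subspace, we may assume that the support of $X$ affinely spans $\R^D$. By~\eqref{bayes}, conditioning on $Y$ does not change this support, so $M$ is always positive definite. Also, by data processing,
\begin{equation}\label{budget}
\I(S : Y) \leq \I(S : X) = \H(S) - \H(X') = k(X).
\end{equation}

Fix a positive integer $n$. By Lemma~\ref{cts}, $\Phi$ attains a minimum on the compact set $\{Q : 0 \preceq Q \preceq n \Id\}$. Let $Q$ be a minimiser, take $L = Q^{1/2}$, and write $Y_n$ for the corresponding observation. Let $V_n$ be the span of the eigenvectors of $Q$ with eigenvalue less than $n$.

If $v \in V_n$, then $Q + \eps vv^\top \preceq n \Id$ for small $\eps > 0$. Minimality and Proposition~\ref{key} therefore force
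\[ |LMv|^2 \geq \tfrac12 \langle v, Mv \rangle \qquad \text{for all } v \in V_n. \]
Choose a basis $(v_i)$ of $V_n$ for which the vectors $M^{1/2} v_i$ are orthonormal. By~\eqref{delta-def}, $\delta$ is the squared Hilbert--Schmidt norm of $LM^{1/2}$, so
\[ \delta \geq \sum_i |LM^{1/2} (M^{1/2} v_i)|^2 \geq \tfrac12 \dim V_n. \]
Since $\Phi(Q) \leq \Phi(0) = 0$, this and~\eqref{budget} give
\begin{equation}\label{finite-n}
\I(X : Y_n) + \tfrac12 \dim V_n \leq 8 k(X).
\end{equation}

It remains to let $n \to \infty$, using the same $X$ and $Z$ for every $n$. Let $P_n$ be the orthogonal projection with kernel $V_n$. Along a subsequence, $P_n$ converges to an orthogonal projection $P$ whose kernel $V$ has the same dimension as $V_n$. Since $P_n L = \sqrt{n} P_n$, along this subsequence we have
\[ n^{-1/2} P_n Y_n = P_n X + n^{-1/2} P_n Z \longrightarrow PX \]
almost surely. Let $R_n$ be the point of the finite support of $PX$ nearest to $n^{-1/2} P_n Y_n$, with ties broken by a fixed ordering. Then $\P(R_n = PX) \to 1$. Mutual information is a continuous function of the joint distribution on a fixed finite set, so by data processing
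\[ \I(X : Y_n) \geq \I(X : R_n) \longrightarrow \I(X : PX) = \H(\pi(X)). \]
Together with~\eqref{finite-n}, this proves the theorem.
\end{proof}

\section{Sets with small doubling}\label{sec-sets}

We finish by specialising to uniform distributions. If $X$ is uniform on $A$, then Theorem~\ref{ent-main} and~\eqref{ent-bounds} provide a coset of $V$ whose intersection $A'$ with $A$ satisfies
\begin{equation}\label{sets}
|A'| \geq e^{-8k(X)} |A|, \qquad \dim A' \leq 16 k(X).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{ent-bounds}, $k(X) \leq \log |A+A| - \log |A| \leq \log K$. Now apply~\eqref{sets}.
\end{proof}

\begin{remark*}
To recover the exact form~\eqref{gmt-bound}, we may assume $|A| \geq 2$. Then $|A+A| \geq 2|A|-1$, so $\log K \geq \log \frac32 > \frac25$. Every admissible $C_{\PFR}$ is at least $1$, because a basis of $\F_2^n$ has doubling at most $n$ and meets each coset of a subspace of size at most $n$ in at most $1 + \log_2 n$ points. Hence $8 \log K \leq 20 \log^{2 - 1/C_{\PFR}} K$.
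\end{remark*}

\begin{proof}[Proof of Corollary~\ref{bipartite}]
Let $X, X'$ be uniform on $A$ and $X_B$ uniform on $B$, all independent. Data processing gives $\I(X : X + X' - X_B) \leq \I(X : X - X_B)$, which is the Ka\u{\i}manovich--Vershik inequality~\cite{kv}
\[ \H(X + X' - X_B) \leq 2\H(X - X_B) - \H(X_B). \]
The left-hand side is at least $\H(X+X')$, so $k(X) \leq 2d$. By symmetry $k(X_B) \leq 2d$. Apply~\eqref{sets} to each of $A$ and $B$.
\end{proof}

\appendix

\section{Standard facts about entropy and Gaussians}\label{app}

\subsubsection*{Entropy}
The following may be found in~\cite{ct}. If $X$ takes values in a finite set $A$, then
\begin{equation}\label{ent-bounds}
\H(X) \leq \log |A|, \qquad \max_x \P(X = x) \geq e^{-\H(X)}.
\end{equation}
The mutual information $\I(X:Y) = \H(X) - \H(X|Y)$ is non-negative and satisfies the chain rule $\I(X : Y, W) = \I(X : Y) + \I(X : W | Y)$. The data processing inequality says that $\I(X : W) \leq \I(X : Y)$ whenever $X$ and $W$ are independent given $Y$.

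\subsubsection*{Weak observations}
The next expansion is well known; see~\cite{gsv}. We include a proof because we need the error to be uniform in the distribution of $X$.

\begin{lemma}\label{weak}
Let $X$ take finitely many values, and let $U$ be a real function of $X$ with $|U| \leq B$. Let $W = \sqrt{\eps}\, U + N$, where $0 < \eps \leq 1$ and $N$ is a standard Gaussian independent of $X$. Then
\[ \I(X : W) = \tfrac{\eps}{2} \Var(U) + O(\eps^2), \]
with an implied constant depending only on $B$.
\end{lemma}

\begin{proof}
At the cost of doubling $B$, assume $\E U = 0$. Relative to the law of $N$, the density of $W$ given $X$ is $\exp(\sqrt{\eps}\, U w - \frac{\eps}{2} U^2)$. Let $\rho(w)$ be the expectation of this, which is the unconditional density. Then
\[ \I(X : W) = \E \bigl( \sqrt{\eps}\, U W - \tfrac{\eps}{2} U^2 - \log \rho(W) \bigr) = \tfrac{\eps}{2} \E U^2 - \E \log \rho(W). \]
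If $U'$ is an independent copy of $U$, then Gibbs' and Jensen's inequalities give
\[ 0 \leq \E \log \rho(W) \leq \log \E \rho(W) = \log \E \rho(N)^2 = \log \E e^{\eps U U'}. \]
The last expression is $O(\eps^2)$, since $\E UU' = 0$.
\end{proof}

\subsubsection*{A Poincar\'e inequality}
We also use a familiar refinement of the Gaussian Poincar\'e inequality.

\begin{lemma}\label{poincare}
Let $Z$ be a standard Gaussian in $\R^m$. Let $b \colon \R^m \to \R$ be smooth, with $b$ and $\nabla b$ bounded and $\E\, b(Z) = 0$. Then
\[ 2\, \E\, b(Z)^2 \leq \E |\nabla b(Z)|^2 + |\E \nabla b(Z)|^2. \]
\end{lemma}

\begin{proof}
Expand $b = \sum_{|\alpha| \geq 1} b_\alpha h_\alpha$ in orthonormal Hermite polynomials. By Gaussian integration by parts, $\partial_i b = \sum_{\alpha : \alpha_i \geq 1} \sqrt{\alpha_i}\, b_\alpha h_{\alpha - e_i}$. Thus
\[ \E |\nabla b(Z)|^2 = \sum_\alpha |\alpha| b_\alpha^2, \qquad |\E \nabla b(Z)|^2 = \sum_{|\alpha| = 1} b_\alpha^2 . \]
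In the sum of these two expressions, each $b_\alpha^2$ has coefficient at least $2$.
\end{proof}

\end{document}
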